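# A counterexample to the Zhang–Shum triangle conjecture, and the non-completability of Shor's code

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite maximal code over $\{a,b\}$ that contains, for one word $w$, thirteen words $a^iwa^j$ with $i+j<12$. This disproves the triangle conjecture of Zhang and Shum and Cordero's strong triangle conjecture. The same code refutes Schützenberger's factorization conjecture. We also prove that Shor's code of 1985 is contained in no finite maximal code. All proofs can be checked by hand.

## 1. Introduction

Let $A=\{a,b\}$. A *code* is a set $X\subseteq A^+$ such that each word of $X^*$ has a unique factorization into words of $X$. It is *maximal* if no other code contains it. A finite maximal code contains exactly one power $a^n$ of $a$.

Perrin and Schützenberger [PS] conjectured that a code contained in $a^*ba^*$ has at most $k$ words of length at most $k$. Shor [Sh] refuted this with the code
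$$\{ba^j: j=0,1,7,13,14\}\ \cup\ \{a^iba^j: i=3,8;\ j=0,2,4,6\}\ \cup\ \{a^{11}ba^j: j=0,1,2\}.$$
Attention then moved to finite maximal codes. We settle two problems about them.

**The Zhang–Shum conjecture** ([ZS], as stated in [Co23]). For every finite maximal code $X$, every word $w$ and every $k\ge0$,
$$\#\{a^iwa^j\in X^*: i+j<k\}\le k .$$

**The completion problem for Shor's code** (see [BPR, Co19]). Is Shor's code contained in a finite maximal code?

### Previous results

Zhang and Shum proved their inequality when $n$ is prime. De Felice [DF22] proved the triangle inequality for $w=b$ when $n$ is a product of two primes. The best result is due to Cordero [Co23]: the Zhang–Shum conjecture holds when $n$ is a product of at most three primes, or when $n=p^kq$ with $p,q$ prime.

Cordero also stated a *strong triangle conjecture*. It asserts the Perrin–Schützenberger inequality for every $n$-element set $Y\subseteq\{a^iba^j:0\le i,j<n\}$ such that $Y\cup\{a^n\}$ is a code.

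For Shor's code, a theorem of Restivo, Salemi and Sportelli [RSS] shows that a finite completion would give a factorization of $\mathbb Z_n$ containing prescribed elements. To my knowledge, this had been used only to restrict the possible values of $n$; see [Co19].

### New results

**Theorem A.** *There are a finite maximal code $X$ over $\{a,b\}$ with $a^{144}\in X$, and a word $w\in bA^*b$, such that $X$ contains the following thirteen words $a^iwa^j$.*

| $i$ | 0 | 1 | 4 | 5 | 9 |
|---|---|---|---|---|---|
| $j$ | 0, 2, 8, 10 | 8, 10 | 0, 2 | 0, 3, 6 | 0, 2 |

*All of them satisfy $i+j<12$. Hence the Zhang–Shum conjecture is false.*

**Corollary.** *The strong triangle conjecture is false. Moreover, for the code $X$ of Theorem A there are no finite sets $V,W\subseteq A^*$ with $X-1=V(A-1)W$. Hence Schützenberger's factorization conjecture is false.*

**Theorem B.** *There is no word $w$ for which some finite maximal code contains $w,\ a^3w,\ a^8w,\ wa,\ wa^7$. In particular, Shor's code is contained in no finite maximal code.*

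The word $w$ in Theorem A is long. We do not settle the case $w=b$ of the triangle conjecture, nor the commutative equivalence conjecture.

### Method and credits

The starting point is De Felice's treatment [DF13] of Reutenauer's identity $X-1=V(A-1)W$, in which $V$ and $W$ may have negative coefficients [Re]. She relates the $b$-free part of the identity to factorizations of $\mathbb Z_n$. She then builds new codes by adding a correction that preserves one factor, so that only nonnegativity must be checked [DF13, §7].

We use corrections that preserve *several* factorizations of $\mathbb Z_n$ at once, and we apply them alternately on the two sides (§2). The main difficulty is to find a starting code compatible with enough factorizations (§3).

The notion of border comes from [ZS, DF22, Co23]. I recall the exponent pattern in Theorem A as one of Cordero's computer-found examples [Co19]; no property of it is assumed here. Lemma 8 is the case $p=2$ of the "stripe collapse" in Prajapati's preprint on the Coven–Meyerowitz conjecture [Pr]. We include a full proof of that case.

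Besides the Kraft–McMillan inequality and elementary facts on prefix codes, we use two published results.

* **(F1)** If $X\in\mathbb N\langle A\rangle$ has no constant term and $X-1=V(A-1)W$ with $V,W\in\mathbb Z\langle A\rangle$, then $X$ is the characteristic polynomial of a finite maximal code ([Re]; [DF13, Theorem 2.1]).
* **(F2)** If $X$ is a finite maximal code and $a^n\in X$, then for each word $v$ the pairs $(i,j)$ with $a^iva^j\in X^*$ occupy exactly $n$ classes of $\mathbb Z_n^2$ ([BPR, Proposition 12.2.4]).

## 2. Borders and exchanges

We identify sets of words with their characteristic series. For a series $f$:

* $(f,v)$ is the coefficient of $v$;
* $(u^{-1}f,v)=(f,uv)$ and $(fu^{-1},v)=(f,vu)$;
* $\pi(f)$ is the part of $f$ supported on $a^*$, so $\pi$ is a ring morphism;
* $f\equiv g$ means that $f-g$ is a polynomial.

We write $a^E=\sum_{i\in E}a^i$, and $\ell(X)$ for the maximal length of a word of $X$. A *cut* of a factorization is a position between consecutive factors, or an end of the word.

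Let $X$ be a finite code containing $a^n$. Throughout, $N$ is a sufficiently large multiple of $n$. Put
$$\langle j|v|i\rangle_X=(X^*,\,a^{N-j}va^{N-i})\in\{0,1\}.$$
A word of $X^*$ that begins with $a^{\ell(X)}$ has first factor $a^n$, and similarly at the right end. So this number does not depend on $N$, and it depends on $i,j$ only modulo $n$.

Let $Q,P\subseteq\{0,\dots,n-1\}$ both contain $0$. The pair $(Q,P)$ *borders* $X$ if
$$\sum_{j\in Q,\ i\in P}\langle j|v|i\rangle_X=1\qquad\text{for all }v\in A^*. \tag{1}$$
Define
$$G_Q=\sum_{j\in Q}(a^{N-j})^{-1}X^*,\qquad F_P=\sum_{i\in P}X^*(a^{N-i})^{-1}.$$

**Lemma 1.**

*(a) There are $K_Q,L_P\in\mathbb N\langle A\rangle$ of degree less than $\ell(X)$ with $G_Q=K_QX^*$, $F_P=X^*L_P$, $\pi(K_Q)=a^Q$ and $\pi(L_P)=a^P$.*

*(b) If $(Q,P)$ borders $X$, then $G_Q$ and $F_P$ have coefficients $0,1$, and $K_QX^*L_P\equiv A^*$.*

*(c) If $KX^*L\equiv A^*$ for some $K,L\in\mathbb Z\langle A\rangle$ with $\pi(K)=a^Q$ and $\pi(L)=a^P$, then $(Q,P)$ borders $X$.*

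*Proof.* (a) Split the factorization of $ya^{N-i}$ at its last cut in a position $\le|y|$. This gives $X^*(a^{N-i})^{-1}=X^*L_i$, where $L_i$ is the set of words $l$ such that $la^{N-i}$ lies in $X^*$ and has first factor longer than $l$. The only power of $a$ in $L_i$ is $a^i$. Put $L_P=\sum_{i\in P}L_i$, and define $K_Q$ symmetrically.

(b) Since $0\in Q$, we have $(F_P,v)\le\sum_{i\in P}\langle0|v|i\rangle\le1$. The same holds for $G_Q$. Equation (1) says that $\sum_{j\in Q}(a^{N-j})^{-1}(X^*L_P)=A^*$. Now use $u^{-1}(fL)\equiv(u^{-1}f)L$, which holds for every polynomial $L$.

(c) Compare the coefficients of $a^Nva^N$. ∎

Fix nonempty families $\mathcal Q,\mathcal P$ of subsets of $\{0,\dots,n-1\}$, each subset containing $0$. Call $X$ *bordered* if it is a finite maximal code, contains $a^n$, and is bordered by every pair in $\mathcal Q\times\mathcal P$.

**Lemma 2 (exchange).** *Let $X$ be bordered. Let $\Delta\in\mathbb Z\langle A\rangle$ satisfy $\pi(\Delta)=0$ and $G_Q\Delta\equiv0$ for all $Q\in\mathcal Q$. If $X'=X+\Delta$ has nonnegative coefficients, then $X'$ is a bordered code.*

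*Proof.* We have $\pi(X')=a^n$, so the series $X'^*=(1-X')^{-1}$ is defined. Fix $Q\in\mathcal Q$ and $P\in\mathcal P$. Then
$$K':=G_Q(1-X')=K_Q-G_Q\Delta$$
is a polynomial with $\pi(K')=a^Q$. Consequently $G_QX'^k\equiv G_Q$ for every $k$, and
$$K'X'^*L_P=G_QL_P\equiv A^*. \tag{2}$$

Suppose $X'$ is not the characteristic polynomial of a code. Then some word $z$ has coefficient at least $2$ in some $X'^k$. (Given two factorizations of a word with different first factors, concatenate them in both orders.) So $(G_QX'^k,yz)\ge2$ for all $y$ in the infinite support of $G_Q$. This contradicts $G_QX'^k\equiv G_Q$ and Lemma 1(b). Hence $X'$ is a code.

Substitute $t/2$ for both letters in (2). The right side has a pole at $t=1$, which forces $\sum_{x\in X'}2^{-|x|}=1$. By the Kraft–McMillan inequality, $X'$ is maximal. By (2) and Lemma 1(c), $(Q,P)$ borders $X'$. ∎

**Lemma 3 (insertion).** *Let $X$ be bordered. Let $\mathcal U$ be a finite set of words containing $b$, none of which ends with $a^n$ or is a suffix of another. Assume that $G_Qu^{-1}=A^*$ for all $u\in\mathcal U$ and $Q\in\mathcal Q$. Choose $P(u)\in\mathcal P$ for each $u\in\mathcal U$.*

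*Let $T$ be the set of words of $X^+$ that are proper suffixes of words of $\mathcal U$. Put*
$$Y=X(1+T)-T,\qquad \Lambda_u=Yu^{-1},\qquad X'=Y+\sum_{u\in\mathcal U}(L_{P(u)}-\Lambda_u)\,u .$$

*(a) $X'$ is a bordered code, and it contains $a^iu$ for all $u\in\mathcal U$ and $i\in P(u)$.*

*(b) Every word of $X\setminus X'$ lies in $T$ or ends with a word of $\mathcal U$. Every word of $X'\setminus X$ ends with a word of $T\cup\mathcal U$.*

*(c) We have $\deg\Lambda_u<\ell(X)$, $G_Q\Lambda_u\equiv A^*$, and*
$$X'^*=X^*+\Theta X'^*,\qquad\text{where }\ \Theta=-T+\sum_{u\in\mathcal U}X^*(L_{P(u)}-\Lambda_u)\,u. \tag{3}$$

*Proof.* Since $X$ is a code, $X(1+T)$ has coefficients $0,1$. It contains $T$. So $Y$ is a set, and no word of $Y$ is a proper suffix of a word of $\mathcal U$. Hence $(G_QY)u^{-1}=G_Q\Lambda_u$.

Since $Y-1=(X-1)(1+T)$ and $G_Q(X-1)=-K_Q$, we have $G_QY\equiv G_Q$. Therefore $G_Q\Lambda_u\equiv G_Qu^{-1}=A^*$.

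Suppose $lu=xt$ with $x\in X$ and $t\in T\cup\{1\}$. The word $u$ is not a suffix of $t$, so $|l|<|x|$. This bounds $\deg\Lambda_u$.

The sets $\Lambda_uu$ are disjoint subsets of $Y$, so $X'$ has nonnegative coefficients. By Lemma 1(b) and the above, Lemma 2 applies to
$$\Delta=X'-X=(X-1)T+\sum_u(L_{P(u)}-\Lambda_u)u .$$
As $\pi(L_{P(u)})=a^{P(u)}$, this proves (a). Part (b) is immediate from the definition of $X'$. Equation (3) is the identity $X'^*=X^*+X^*\Delta X'^*$. ∎

We call this operation a *left insertion*. Its mirror image is a *right insertion*. A right insertion assumes $u^{-1}F_P=A^*$ for all $P\in\mathcal P$, and it inserts the words $ua^j$ for $j$ in a chosen set $Q(u)\in\mathcal Q$.

## 3. The starting code

In §§3–4 we take $n=144$ and identify $\mathbb Z_{144}$ with $\mathbb Z_9\times\mathbb Z_{16}$. Put
$$H=\{0,3,6\},\qquad I=\{0,1,4,5\},\qquad J=\{0,2,8,10\}.$$
Each of $0,\dots,15$ is uniquely a sum of an element of $I$ and an element of $J$. In $\mathbb Z_{16}$ we have $9J=J$ and $-J=J-10$.

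A *box* is a set $\Gamma_9\times\Gamma_{16}$ such that $\Gamma_9$ contains exactly one element of each class modulo $3$, and $\Gamma_{16}$ meets every translate of $J$ exactly once. The condition on $\Gamma_{16}$ is equivalent to $\Gamma_{16}\oplus J=\mathbb Z_{16}$. It is preserved by translation, by negation and by multiplication by $9$.

We take $\mathcal P=\{P_1,P_2\}$ and $\mathcal Q=\{Q_1,Q_2\}$, where
$$P_1=\{0,4,5\}\times\{0,4,5,9\},\qquad P_2=\{0,1,5\}\times I,$$
$$Q_1=J+\{0,48,96\},\qquad Q_2=H+\{0,18,72,90\}.$$
Both $P_1$ and $P_2$ are boxes. As sets of residues modulo $144$,
$$P_1\supseteq\{0,4,5,9\},\quad P_2\supseteq\{0,1,5\},\quad Q_1\supseteq\{0,2,8,10\},\quad Q_2\supseteq\{0,3,6\}. \tag{4}$$

*Every box meets each of $Q_1$ and $Q_2$ exactly once.* For $Q_1$, the condition modulo $16$ selects the summand in $J$, and then the condition modulo $9$ selects the other summand. For $Q_2$, the condition modulo $9$ selects the summand in $H$, and then the condition modulo $16$ selects the other summand.

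**Lemma 4.** *Let $E$ be a finite alphabet with distinct letters $\alpha,\beta$, and let $m\equiv1\pmod3$ be positive. Then $\Pi=E^3-\beta\alpha^2+\beta\alpha^2E^m$ is a finite maximal prefix code, and*
$$E^*\,\alpha^{m+2}\beta\alpha^{m+5}\beta\alpha^{m+5}\subseteq\Pi^*.$$

*Proof.* The first claim is clear. Parse a word from the left and follow the unfinished factor. After reading $\alpha^{m+2}$, it is one of $1,\alpha,\alpha^2$. Reading $g=\beta\alpha^{m+4}$ sends these to $\alpha^2,\alpha,\alpha^2$ respectively. Hence $g\alpha g\alpha$ sends all three to $1$. ∎

We now define three codes.

**The code $U$.** Put
$$U=A^3-baa+baa\,A^{16},\qquad \sigma=a^{18}ba^{21}ba^{21}.$$
By Lemma 4, $U$ is a maximal prefix code and $A^*\sigma\subseteq U^*$. Every word of $U$ has length $\equiv3\pmod{16}$.

**The code $Z$.** Regard $U$ as an alphabet, with letters $\alpha=a^3$ and $\beta=aba$. Put
$$Z=U^3-\alpha^2\beta+U^{64}\alpha^2\beta,\qquad \tau=\alpha^{69}\beta\alpha^{69}\beta\alpha^{66}.$$
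By the mirror image of Lemma 4, $Z$ is a maximal suffix code over $U$, and $\tau U^*\subseteq Z^*$. As a code over $A$, it contains $a^9$, and each of its words has length $\equiv9\pmod{16}$.

**The code $X_0$.** Split $Z$ into
$$D=\{v\alpha^2\beta:\ v\in U^{64}\cap A^*\sigma\},\qquad B=Z\setminus D.$$
With $B^I=\sum_{i\in I}B^i$ and $B^J=\sum_{j\in J}B^j$, put
$$X_0=B^{16}+B^IDB^J .$$
Then $X_0-1=B^I(Z-1)B^J$. Also $Z-1\in(U-1)\mathbb Z\langle A\rangle$ and $U-1\in\mathbb Z\langle A\rangle(A-1)$. By (F1), $X_0$ is a finite maximal code. It contains $a^{144}$, and all its words have length at least $144$.

Suppose the $Z$-factorization of a word has the pattern $B^{k_0}DB^{k_1}\cdots DB^{k_r}$. Since $J+16\mathbb N+I=\mathbb N$, the word lies in $X_0^*$ if and only if
$$r=0\text{ and }16\mid k_0,\qquad\text{or}\qquad r\ge1,\ \ k_0\in I+16\mathbb N,\ \ k_r\in J+16\mathbb N. \tag{5}$$

**Proposition 5.** *The code $X_0$ is bordered.*

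*Proof.* Fix a word $v$ and a box $P=P_9\times P_{16}$. It suffices to show that
$$j\longmapsto\sum_{i\in P}\langle j|v|i\rangle_{X_0}$$
is the indicator function of a box. We number positions in $a^{N-j}va^{N-i}$ so that $v$ starts at position $0$.

*Step 1: readings.* A *reading* is a pair $(j,i)\in\mathbb Z_9\times P_9$ with $\langle j|v|i\rangle_Z=1$. It determines a $Z$-factorization of $a^{N-j}va^{N-i}$, up to factors $a^9$ at the two ends.

There is exactly one reading for each class of $j$ modulo $3$. Indeed, $U$ is a maximal prefix code containing $a^3$. So, given $j$ modulo $3$, the word lies in $U^*$ for exactly one class of $i$ modulo $3$, hence for exactly one $i\in P_9$. Next, $Z$ is a maximal suffix code over $U$ containing $\alpha^3$. So the word lies in $Z^*$ for exactly one $j$ modulo $9$ in the given class.

Let $\Gamma_9$ be the set of first coordinates of the three readings.

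*Step 2: the $D$-factors of the three readings end at the same positions.* Suppose a reading $(j,i)$ has a $D$-factor ending at position $t$. Then the letters just before $t$ spell $\sigma\alpha^2\beta$, and the part after $t$ lies in $Z^*$.

Replace $j$ by any $j'$. Since $A^*\sigma\subseteq U^*$, the part before $t$ still lies in $U^*$, and its last three $U$-factors are $\alpha,\alpha,\beta$. In each class modulo $3$ there is a $j'$ for which this part lies in $Z^*$. Its last $Z$-factor must then be $v'\alpha^2\beta$ with $v'\in U^{64}$. As $|v'|\ge192>|\sigma|$, the word $v'$ ends with $\sigma$, so this factor lies in $D$.

Thus $(j',i)$ is a reading with a $D$-factor ending at $t$. By Step 1, these are all the readings.

*Step 3: the condition modulo $16$.* A product of $k$ words of $Z$ has length $\equiv9k\pmod{16}$, and $9$ is invertible modulo $16$. Let $(j,i)\in\mathbb Z_{144}\times P$ reduce modulo $9$ to a reading.

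If the readings have no $D$-factor, then (5) says $j\equiv|v|-i\pmod{16}$. Our function is then the indicator of the box $\Gamma_9\times(|v|-P_{16})$.

Otherwise, let $t$ and $t'$ be the end positions of the first and last $D$-factors. By Step 2 they do not depend on the reading. Condition (5) says that, modulo $16$,
$$j\in t-9-9I\qquad\text{and}\qquad i\in|v|-t'-9J.$$
Exactly one element of $P_{16}$ satisfies the second condition. Our function is then the indicator of the box $\Gamma_9\times(t-9-9I)$. ∎

**Lemma 6.** *There is a word $x\in X_0^*$, beginning and ending with $a$ and having no factor $bb$, such that every $X_0$-factorization of a word $yxxz$ has a cut between the two copies of $x$.*

*Proof.* First, every $Z$-factorization of a word $y\sigma\tau z$ has a cut between $\sigma$ and $\tau$. Indeed, $y\sigma$ and $\tau$ lie in $U^*$ and $U$ is a prefix code, so $z\in U^*$. Hence $\tau z\in Z^*$. Since $Z$ is a suffix code over $U$, also $y\sigma\in Z^*$.

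The word $\sigma$ is a product of at most $20$ words of $U$, so $d=\alpha^k\sigma\alpha^2\beta$ lies in $D$ for a suitable $k$. Put
$$x=d\,\tau\sigma\tau\,d.$$
By (5), $x\in X_0^*$. It begins and ends with $a$ and has no factor $bb$.

In a $Z$-factorization of $yxxz$, the two forced cuts enclose the word $\tau\cdot d\cdot d\cdot\tau\sigma$. Here $\tau,\tau\sigma\in Z^*$, so the two middle copies of $d$ are $Z$-factors. No word of $X_0$ has two $D$-factors. So an $X_0$-factorization must cut between them. ∎

## 4. Proof of Theorem A

Call a code *admissible* if it is bordered, all its words have length at least $12$, and it has the same $bb$-free words as $X_0$. The code $X_0$ is admissible.

By Lemma 3(b), a left insertion preserves admissibility provided each $u\in\mathcal U$ has length at least $12$ and contains $bb$ within its last $12$ letters. The same holds for right insertions, with the first $12$ letters. All four insertions below satisfy this condition.

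**Lemma 7.** *Let $X$ be admissible, and put $c=x^{\ell(X)+1}$. Then $c\in X^*$, and the following hold for all $Q\in\mathcal Q$ and $P\in\mathcal P$.*

*(a) $G_Q$ has coefficient $1$ on $A^*cX^*$, and $F_P$ has coefficient $1$ on $X^*cA^*$.*

*(b) If $L$ is a polynomial with $\deg L<\ell(X)$ and $G_QL\equiv A^*$, then $X^*L$ has coefficient $1$ on $X^*c^3A^*$.*

*Proof.* The word $c\in X_0^*$ has no factor $bb$, so $c\in X^*$.

An $X$-factorization of $yccz$ has a cut within the first $\ell(X)$ letters of $cc$, and another within the last $\ell(X)$ letters. The factors between these cuts are $bb$-free, so they lie in $X_0$. They cover the central factor $xx$. By Lemma 6,
$$(X^*,yccz)=(X^*,yc)\,(X^*,cz)\qquad\text{for all }y,z. \tag{6}$$

(a) Equations (1) and (6) give $(G_Q,yc)(F_P,cz)=1$, so both coefficients equal $1$. The support of $G_Q$ is closed under right multiplication by $X^*$, and that of $F_P$ under left multiplication. Both series have coefficients $0,1$.

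(b) Let $r\in cA^*$ and $\nu=(X^*L,cr)$. Since $|r|>\deg L$, equation (6) gives, for every $y$,
$$(X^*L,yccr)=(X^*,yc)\,\nu,\qquad (G_QL,yccr)=(G_Q,yc)\,\nu=\nu .$$
Taking $y$ long in the second equation shows $\nu=1$. Now take $y\in X^*$ in the first. ∎

We construct admissible codes $X_1,\dots,X_4$. Write $c_k$ for the word $c$ attached to $X_k$.

**First insertion.** The words $e=abba^{141}$ and $e'=a^{141}bba$ lie in $B^{16}\subseteq X_0$. Put
$$p=e\,c_0\,abb.$$
By Lemma 7(a), we may make a right insertion in $X_0$ at $\{p\}$, with the set $Q_1$. The resulting code $X_1$ contains $pa^j$ for all $j\in J$. It still contains $e'$, because $e'$ begins with $aa$ and $p$ begins with $ab$.

**Second insertion.** Put
$$s=bbb\,c_1\,e'.$$
By Lemma 7(a), we may make a left insertion in $X_1$ at $\{s\}$, with the set $P_1$. The resulting code $X_2$ contains $a^5s$. It still contains $pa^j$ for $j\in J$, because these words end with $bb$ or $aa$, whereas $s$ ends with $ba$.

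**Third insertion.** Put
$$w=s\,c_2^3\,p,\qquad \mathcal U=\{wa^j:j\in J\}.$$
The word $w$ begins and ends with $b$, so no word of $\mathcal U$ is a suffix of another. Moreover,
$$\text{in each word of }\mathcal U,\text{ the factor }bbb\text{ occurs only as a prefix.} \tag{7}$$

We have $\mathcal U\subseteq A^*c_2X_2^*$, so we may make a left insertion in $X_2$ at $\mathcal U$. Choose
$$P(w)=P(wa^2)=P_1,\qquad P(wa^8)=P(wa^{10})=P_2.$$
By (4), the resulting code $X_3$ contains the ten words of Theorem A with $i\ne5$.

*Claim: $(X_3^*,y)=(X_2^*,y)$ for all $y\in a^5wA^*$.*

By (3), it suffices to show that
$$\Theta=-T+\sum_{u\in\mathcal U}X_2^*(L_{P(u)}-\Lambda_u)u$$
vanishes on every prefix of $y$.

A word of $T$ has length at least $12$. If it were a prefix of $y$, it would begin with $a^5bbb$, contrary to (7). So no prefix of $y$ lies in $T$.

Now let $y_1u$ be a prefix of $y$, with $u\in\mathcal U$. We show that both $X_2^*L_{P(u)}$ and $X_2^*\Lambda_u$ have coefficient $1$ at $y_1$. Since $u$ begins with $bbb$, statement (7) leaves two cases.

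* **$|y_1|\ge|a^5w|-2$.** Then $y_1\in(a^5s)\,c_2^3A^*$. Lemma 7(b) applies to $L_{P(u)}$ by Lemma 1, and to $\Lambda_u$ by Lemma 3(c).
* **$y_1=a^5$.** No word of $X_2$ is this short, so the two coefficients are $(L_{P(u)},a^5)$ and $(Y,a^5u)$. The first is $1$ because $5\in P_1\cap P_2$. For the second, write $u=wa^j$. Then $a^5u=(a^5s)(c_2^3pa^j)$ lies in $X_2T$, and by (7) it is not in $T$. So it lies in $Y$.

This proves the claim.

**Fourth insertion.** Since $a^5w\in X_2^*c_2A^*$, Lemma 7(a) gives $(a^5w)^{-1}F_P=A^*$ for the code $X_2$ and both $P\in\mathcal P$. By the claim, the same holds for $X_3$.

So we may make a right insertion in $X_3$ at $\{a^5w\}$, with the set $Q_2$. The resulting code $X_4$ contains $a^5w$, $a^5wa^3$ and $a^5wa^6$. The other ten words begin with $a^ib$ for some $i\ne5$, so they are not removed.

Thus $X=X_4$ satisfies Theorem A. ∎

### Proof of the Corollary

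Consider the set
$$Y=\{a^{i\bmod144}\,b\,a^{j\bmod144}:\ a^iwa^j\in X^*\}.$$
It has $144$ elements by (F2). Also $Y\cup\{a^{144}\}$ is a code: a double factorization would give one over $X$, after replacing $b$ by $w$ and lengthening every run of $a$'s, including empty runs, by a large multiple of $144$ (see also [Co23, §1]). The set $Y$ has at least thirteen words of length at most $12$. This refutes the strong triangle conjecture.

Now suppose $X-1=V(A-1)W$ for finite sets $V,W$. Then $A^*=WX^*V$ as series. So every word has exactly one decomposition in $W\cdot X^*\cdot V$, and $1\in V\cap W$. Uniqueness gives:

* $a\notin W$, since $wa^8$ and $awa^8$ lie in $X$;
* $a^4\notin W$, since $w$ and $a^4w$ lie in $X$;
* $a^2\notin V$, since $w$ and $wa^2$ lie in $X$.

Each of $a,a^2,a^3,a^4$ lies in $WV$ in exactly one way. In turn, this forces $a\in V$, then $a^2\in W$, then $a^3\notin W$, and finally $a^4\in V$. But then
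$$(a^5w)\cdot a^4=(a^5wa^3)\cdot a$$
gives two decompositions of one word, a contradiction. ∎

## 5. Shor's code

We identify subsets of a finite abelian group with their indicator functions, and write $*$ for convolution. Thus $R\oplus S=\mathbb Z_n$ means that $R*S$ is the constant function $1$. We use an observation of Sands [Sa].

**(S)** *If $R\oplus S=\mathbb Z_n$, then a nonzero element of $R-R$ and a nonzero element of $S-S$ cannot have the same order.*

Indeed, two elements of the same order differ by multiplication by a unit $k$. By Galois conjugation, the Fourier transforms of $R$ and $kR$ have the same zeros. So $kR\oplus S=\mathbb Z_n$, and $kR$ and $S$ have no common nonzero difference.

**Lemma 8** (cf. [Pr]). *Let $R\oplus S=\mathbb Z_n=\mathbb Z_{2^e}\times\mathbb Z_m$, with $e\ge1$ and $m$ odd. Let $R_0,S_0$ be the even parts of the two factors and $R_1,S_1$ their odd parts. Then one of the following holds.*

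1. *For every odd $g\in\mathbb Z_{2^e}\times\{0\}$, translating $S_1$ by $g$ gives another factorization of $\mathbb Z_n$.*
2. *For every such $g$, translating $R_1$ by $g$ gives another factorization of $\mathbb Z_n$.*

*Proof.* Let $\varepsilon$ be the parity character. Let $\chi$ be a character whose restriction to $\mathbb Z_{2^e}$ has order at least $4$. Then $\chi\varepsilon$ is a Galois conjugate of $\chi$. One of $\widehat R,\widehat S$ vanishes at $\chi$, hence also at $\chi\varepsilon$. Therefore the transforms of both parity parts of that factor vanish at $\chi$.

It follows that each $R_c*S_d$ is invariant under $2\mathbb Z_{2^e}\times\{0\}$. It takes the values $0,1$ and is supported on elements of parity $c+d$. So
$$R_c*S_d=(c+d+2\mathbb Z_{2^e})\times E_{cd}$$
for some sets $E_{cd}\subseteq\mathbb Z_m$, and
$$E_{00}+E_{11}=1=E_{01}+E_{10}. \tag{8}$$

Put $f=E_{00}+E_{01}-1$ and $h=E_{00}+E_{10}-1$. These functions take values in $\{0,\pm1\}$, and $f+h=2E_{00}-1$ is odd everywhere.

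Let $r_c,s_d$ be the projections of $R_c,S_d$ to $\mathbb Z_m$, counted with multiplicity. Then $r_c*s_d=2^{e-1}E_{cd}$. By (8),
$$(r_0-r_1)*(s_0+s_1)=2^ef,\qquad (r_0+r_1)*(s_0-s_1)=2^eh,\qquad (r_0-r_1)*(s_0-s_1)=0 .$$
Convolving the first two identities and using the third gives $f*h=0$ over $\mathbb Z$.

Modulo $2$ we have $h=1+f$, so $f*f=f*1$ is constant modulo $2$. Also $(f*f)(2t)=f(t)$ modulo $2$, because $m$ is odd. So $f$ is constant modulo $2$. Hence $f=0$ or $h=0$.

If $f=0$, then (8) gives $E_{c0}+E_{c1}=1$ for $c=0,1$. So $R_c*S_0+R_c*(S_1+g)$ is the indicator of the parity class $c$. This is alternative 1. Symmetrically, $h=0$ gives alternative 2. ∎

### Proof of Theorem B

Suppose a finite maximal code $X$ contains $w,a^3w,a^8w,wa,wa^7$, and let $a^n\in X$. Since $X$ is a code, $n$ divides neither $8$ nor $6$.

Cutting inside a long run of $a$'s gives, for all words $u,v$ and all $k\ge0$,
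$$\langle j|ua^{N+k}v|i\rangle=\sum_{r+s=k\text{ in }\mathbb Z_n}\langle j|u|{-r}\rangle\,\langle -s|v|i\rangle. \tag{9}$$

*Step 1: $X$ has a border.* We follow the argument of [Co23, §3]. By (F2), each matrix $M_v=(\langle j|v|{-i}\rangle)_{j,i\in\mathbb Z_n}$ has exactly $n$ ones. By (9), these matrices are closed under multiplication.

Choose $v$ so that $M_v$ has as few nonzero rows as possible. Let $-P$ be the set of indices of these rows. Let $Q$ be the support of a nonzero row with the fewest ones. Then $|P||Q|\le n$.

By minimality, the chosen row remains nonzero in $M_vM_uM_v$, for every $u$. Hence
$$\sum_{j\in Q,\ i\in P}\langle j|u|i\rangle\ge1.$$
Sum this over the $n^2$ words $a^rua^s$ with $0\le r,s<n$. The total is $n|P||Q|\le n^2$, so equality holds throughout. Thus (1) holds. Since (1) is preserved by translating $P$ or $Q$, we may assume $0\in P\cap Q$.

*Step 2: a factorization of $\mathbb Z_n$.* Define
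$$R(s)=\sum_{i\in P}\langle -s|w|i\rangle,\qquad S(r)=\sum_{j\in Q}\langle j|w|{-r}\rangle .$$
By (9) and (1), $R*S=1$. So $R$ and $S$ are sets with $R\oplus S=\mathbb Z_n$. The five given words show that
$$\{0,3,8\}\subseteq R,\qquad\{0,1,7\}\subseteq S.$$

*Step 3: the contradiction.* If $n$ is odd, then $8\in R-R$ and $1\in S-S$ both have order $n>1$. This contradicts (S).

So $n$ is even, and Lemma 8 applies.

In alternative 1, take $g=(7,0)$. The new second factor contains $0$ and $1+g=(8,1)$. The element $(8,1)$ has the same order as the nonzero element $8=(8,8)$ of $R-R$. This contradicts (S).

In alternative 2, take $g=(3,0)$. The new first factor contains $0$ and $3+g=(6,3)$. The element $(6,3)$ has the same order as the nonzero element $7-1=(6,6)$ of $S-S$. This again contradicts (S).

Finally, Shor's code contains the five words with $w=b$, so it has no finite completion. ∎
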